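\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\newtheorem*{claim}{Claim}
\def\Z{\mathbb{Z}} \def\R{\mathbb{R}} \def\Q{\mathbb{Q}}
\def\s{\mathfrak{s}} \def\sm{\setminus} \def\a{\alpha}

\begin{document}
\title[Smoothings of aspherical symplectic $4$--manifolds]{On the smooth topology of aspherical symplectic $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed aspherical symplectic $4$--manifold. Stern asked whether $X$ has only one smooth structure, and a conjecture of Baldridge and Kirk predicts that its symplectic smoothings are all diffeomorphic. Friedl and Vidussi proposed these two statements as ways to pass from the topological to the smooth classification of symplectic Calabi--Yau $4$--manifolds. We show that both are false. We construct a closed aspherical topological $4$--manifold with infinitely many smooth structures, all of them symplectic, with the same symplectic class and the same canonical class. No two of them have diffeomorphic finite covers.
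\end{abstract}
\maketitle

\subsection{Introduction}
A closed symplectic $4$--manifold with canonical class $K=0$ is called \emph{symplectic Calabi--Yau} (SCY). The known examples are the $K3$ surface and the orientable $T^2$--bundles over $T^2$, and it has been suggested that there are no others \cite{Li06,Do08}. The bundles are aspherical, and in the topological category they can be recognized from their fundamental groups \cite{FV13}:

\begin{theorem} \textbf{\emph{(Friedl--Vidussi)}} \label{thm:fv}
Let $G$ be the fundamental group of a $4$--dimensional infrasolvmanifold. Then any two SCY manifolds with fundamental group $G$ are aspherical and homeomorphic.
\end{theorem}

One would like to replace ``homeomorphic'' by ``diffeomorphic''. Friedl and Vidussi single out two general statements, each of which would allow this. The first is a positive answer to a question of Stern, recorded in \cite{FV13}: does a closed aspherical (symplectic) $4$--manifold have at most one smooth structure? The second is a conjecture of Baldridge and Kirk \cite[Conjecture 23]{BK07}, by which the minimizers of the Euler characteristic for a given fundamental group are determined up to diffeomorphism by their intersection form.

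If one drops the symplectic form, both statements are now known to fail \cite{DHHRS24}:

\begin{theorem} \textbf{\emph{(Davis--Hayden--Huang--Ruberman--Sunukjian)}} \label{thm:dhhrs}
There are pairs of closed aspherical $4$--manifolds that are homeomorphic but not diffeomorphic.
\end{theorem}

More recently Baykur \cite{Ba26} found, for each $N$, a closed nonorientable aspherical $4$--manifold with at least $N$ smooth structures. Neither result concerns symplectic manifolds. In particular, Theorem \ref{thm:dhhrs} rests on the Davis reflection trick, which assembles copies of one manifold taken with both orientations and provides no symplectic form.

In this paper we settle the symplectic case.

\begin{theorem} \label{thm:main}
There are closed aspherical symplectic $4$--manifolds $(X_n,\omega_n)$, $n\geq 0$, with the following properties:
\begin{enumerate}
\item for each $n$ there is a homeomorphism $X_0\to X_n$ that identifies the classes of the symplectic forms and the canonical classes;
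\item if $m\neq n$, then no finite cover of $X_m$ is diffeomorphic, with either orientation, to a finite cover of $X_n$.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{cor:bk}
The Baldridge--Kirk conjecture fails for symplectic manifolds. There is a group $G$ for which infinitely many pairwise nondiffeomorphic symplectic $4$--manifolds, all with the same intersection form, minimize the Euler characteristic among closed oriented $4$--manifolds with fundamental group $G$.
\end{corollary}

The $X_n$ are Luttinger surgeries on one Lagrangian torus, which lies in a copy of Gompf's infinite order cork \cite{Go17}. In Section \ref{sec:domains} we enlarge the cork to a Liouville domain $W$ of prescribed homotopy type. We show that the surgered domain $W_m$ embeds in $W_n$, in a homologically standard way, only if $m$ divides $n$. In Section \ref{sec:closure} we give a symplectic substitute for the reflection trick. We surround $W$ by a ring of overlapping Lagrangian tori and take symplectic sums along them, after which the boundary is $\pi_1$--injective and can be capped by surface bundles. In Section \ref{sec:diffeo} we take $\pi_1(W)$ to have Serre's property (FA). A diffeomorphism $X_m\to X_n$ must then lift to the covers associated with $\pi_1(W)$, and this leads to an embedding of the forbidden kind.

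Several ideas are taken from earlier work. The cork, and the way it sits in a manifold made from elliptic surfaces, are due to Gompf. Teng \cite{Te26} showed that this cork is Stein, and infinite families of contractible Stein fillings, related by powers of a contactomorphism, appear in \cite{HS26}. From \cite{DHHRS24} we take the plan of attaching a handle of positive genus to a cork and detecting the twist in an infinite cover exhausted by boundary sums. The final capping step follows Eliashberg \cite{El04} and Kronheimer--Mrowka \cite{KM04}.

We stress that our manifolds have $K\neq 0$, and that we do not decide whether Theorem \ref{thm:fv} holds smoothly. What Theorem \ref{thm:main} shows is that such a result cannot follow from asphericity or from minimality of the Euler characteristic, even after passing to finite covers.

\section{Exotic Liouville domains} \label{sec:domains}

Manifolds are smooth and oriented, and corners are rounded without comment. A \emph{$2$--handlebody} is a compact connected $4$--manifold built from handles of index at most $2$.

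\subsection{Seiberg--Witten invariants}
Let $Z$ be a closed $4$--manifold with $b_+(Z)>1$. We write $SW(Z,\s)\in\Z$ for the Seiberg--Witten invariant of a spin$^c$ structure $\s$. Its sign will play no role. We use three standard facts.

\begin{itemize}
\item[(S1)] If $S\subset Z$ is a connected surface of genus $g\geq1$ and square zero, and $|c_1(\s)\cdot[S]|>2g-2$, then $SW(Z,\s)=0$ \cite{KM94}.
\item[(S2)] If $R$ is $\overline{\mathbb{CP}}{}^2$ or a rational homology sphere, then $\s$ extends to a spin$^c$ structure on $Z\# R$ with the same invariant \cite{FS95,KMT95}.
\item[(S3)] Let $T\subset Z$ be a framed torus with meridian $\mu$, let $\gamma$ be a curve on $T$, and let $Z_n$ be the surgery on $T$ that kills $\mu+n\gamma$. Suppose that $T$ lies in a compact contractible $4$--dimensional submanifold which stays contractible after each of these surgeries. Use the complement of that submanifold to identify the homology groups, and the spin$^c$ structures, of all the $Z_n$. Then for each $\s$ there is an integer $\kappa$ with
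\[ SW(Z_n,\s)=\pm\bigl(SW(Z,\s)+n\kappa\bigr)\quad\text{for all } n. \]
\end{itemize}
Statement (S3) is the formula of Morgan, Mrowka and Szab\'o \cite{MMS97}. The sums in that formula have a single term for $Z$ and $Z_n$, because the core tori are nullhomologous.

\subsection{Gompf's cork}
Let $I=[-1,1]$ and let $\Theta$ be a once--punctured torus. Let $a,b\subset\Theta$ be simple closed curves that meet once, and let $\gamma$ be a curve parallel to $\partial\Theta$. Fix a point $w\in\Theta$ near the boundary and distinct points $x_0,x_1,x_2\in S^1$.

Let $P$ be obtained from $\Theta\times S^1$ by surgery on $a\times x_1$ and $b\times x_2$, with coefficients $-1$ and $+1$ relative to the framings given by $\Theta$. Then $P$ is a $\Theta$--bundle over $S^1$, and it is still a product near its boundary. It is the exterior of the figure--eight knot, with meridian $w\times S^1$. Attach a $2$--handle to $I\times P$ along $1\times w\times S^1$, with framing $-1$. The result $C$ is a contractible $2$--handlebody, denoted $C(1,1;-1)$ in \cite{Go17}.

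Put $T=\{-\frac12\}\times\gamma\times S^1\subset C$. Slit $C$ open along $[-\frac34,-\frac14]\times\gamma\times S^1$, and reglue by the product of $\mathrm{id}_{S^1}$ with the $n$--th power of the Dehn twist of the annulus $[-\frac34,-\frac14]\times\gamma$. The result $C_n$ is the surgery on $T$ that kills $\mu+n\gamma$, for the framing given by the slit. The slit lies in a parallel copy of $\partial C$, so $C_n$ is abstractly diffeomorphic to $C$. By Freedman's theorem \cite{Fr82}, the identity of $\partial C=\partial C_n$ extends to a homeomorphism $C\to C_n$.

Whenever $C$ is contained in a $4$--manifold $M$, we write $M_n$ for the result of replacing $C$ by $C_n$. Thus $M_0=M$, and $M_n$ is homeomorphic to $M$.

\begin{lemma} \label{lem:liouville}
$C$ is a Liouville domain in such a way that $T$ is Lagrangian and each $C_n$ is a Luttinger surgery on $T$.
\end{lemma}

\begin{proof}
Let $s$ be the coordinate on $I$, and let $x\colon P\to S^1$ be the fibration. Take coordinates $(r,\varphi)$, $r\leq0$, on a collar of $\partial\Theta$ in which $\gamma$ is a level set of $r$. By a partition of unity over $S^1$, choose a $1$--form $\lambda$ on $P$ such that $d\lambda$ is positive on the fibers and $\lambda=e^r d\varphi$ over the collar. For a large constant $c$, the form $\lambda+cs\,dx$ is a Liouville form on $I\times P$ whose Liouville field points outwards along every face.

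On $I\times\partial P$ the contact form is $d\varphi+cs\,dx$. The curve $\{s=\varphi=0\}$ is therefore Legendrian, and its contact framing is the product framing. It is isotopic to $1\times w\times S^1$ in the part of the boundary where $s\geq 0$. Attaching a Weinstein handle \cite{We91} along it gives $C$.

Near the slit the symplectic form is $e^r dr\wedge d\varphi+c\,ds\wedge dx$. So the slit is foliated by Lagrangian tori parallel to $T$, and it induces the Lagrangian framing. Hence $C_n$ is a Luttinger surgery \cite{ADK03}.
\end{proof}

\subsection{Detecting the surgery coefficient} \label{sec:detect}
We now embed $C$ in a closed manifold. This is the embedding of \cite{Go17}, with a two--component unlink in place of the unknot. We give the details because we have to keep track of a surface.

View $\Theta$ as a neighborhood of $a\cup b$ in a Heegaard torus of $S^3$, with normal collar $I\times\Theta$. We arrange that $1\times a$ bounds a disc $\delta_a$ on the positive side, and that $(-1)\times b$ bounds a disc $\delta_b$ on the negative side. Let $e\subset\Theta$ be a properly embedded arc that crosses $a$ once and misses $b$. Let $L_1$ be the boundary of a small disc $\Delta$ that meets $I\times\Theta$ exactly in $I\times e$. Define $L_2$ in the same way, with $a$ and $b$ exchanged. Then $L_1\cup L_2$ is an unlink, and together with $\gamma$ it forms the Borromean rings. The disc $\delta_a$ meets $L_1$ once and misses $L_2$, while $\delta_b$ meets $L_2$ once and misses $L_1$.

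Fix $g\geq1$, and let $E$ be the elliptic surface $E(2g)$ with a neighborhood of a regular fiber removed. Glue two copies of $E$ to $(S^3\sm\nu(L_1\cup L_2))\times S^1$. In doing so, match the fiber with (meridian)$\,\times S^1$, and the boundary of a section with (longitude)$\,\times x_0$. The result $Z$ is the link surgery manifold \cite{FS98} of the unlink. It is simply connected and has $b_+>1$. Let $f_1,f_2$ be the classes of the two fibers.

Each circle factor of the fiber bounds $12g$ disjoint vanishing discs in $E$. These have framing $-1$ and miss the section. Consider the following three circles in the boundary of $I\times\Theta\times S^1\subset Z$:
\[ 1\times a\times x_1,\qquad (-1)\times b\times x_2,\qquad 1\times w\times S^1 . \]
Each is joined by an annulus to a circle factor of a fiber. For the first two we use the punctured discs $\delta_a\times x_1$ and $\delta_b\times x_2$. For the third we use the product of $S^1$ with an arc that runs from $1\times w$ to $\partial\nu L_2$ and avoids $\delta_a\cup\delta_b\cup\Delta$. The annuli respect the product framings. Capping them with vanishing discs, we obtain three disjoint $2$--handles of framing $-1$, attached ambiently to $I\times\Theta\times S^1$.

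Extend the cores of the first two handles across $I\times\Theta\times S^1$ by the annuli $I\times a\times x_1$ and $I\times b\times x_2$, and remove neighborhoods of these two discs. For any $3$--manifold $Y$, attaching a $2$--handle to $I\times Y$ and removing its extended core yields the product of $I$ with the surgered manifold. Our two handles lie on opposite faces, so the surgery coefficients are $-1$ and $+1$. What remains is thus a copy of $C$ in $Z$.

The disc $\Delta\times x_0$ and the section of the first copy of $E$ form a sphere of square $-2g$. Add $g$ regular fibers of that copy, chosen disjoint from $C$, and resolve the intersection points. We obtain a surface $S\subset Z$ with
\[ \mathrm{genus}(S)=g,\qquad [S]^2=0,\qquad f_1\cdot[S]=1,\qquad f_2\cdot[S]=0 .\]
It meets $C$ in the disc $I\times e\times x_0$, which does not depend on $g$.

\begin{lemma} \label{lem:sw}
There is a spin$^c$ structure $\s$ with $c_1(\s)\cdot[S]=2g$ and $SW(Z_n,\s)=\pm n$ for all $n$.
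\end{lemma}

\begin{proof}
The passage from $Z$ to $Z_1$ is the product of $S^1$ with $\pm1$--surgery on $\gamma\subset S^3$. So $Z_1$ is the link surgery manifold of the Whitehead link, whose Alexander polynomial is $D(t_1,t_2)=\pm\prod_j(t_j^{1/2}-t_j^{-1/2})$. By \cite[\S3]{FS98}, the Seiberg--Witten series of $Z_1$ is
\[ D(e^{2f_1},e^{2f_2})\prod_{j=1}^2(e^{f_j}-e^{-f_j})^{2g-1}=\pm\prod_{j=1}^2(e^{f_j}-e^{-f_j})^{2g}. \]
Let $\s$ have $c_1(\s)=2g(f_1+f_2)$. Then $SW(Z_1,\s)=\pm1$, while $SW(Z_0,\s)=0$ by (S1). Now apply (S3).
\end{proof}

\subsection{Domains of prescribed homotopy type}

\begin{proposition} \label{prop:domain}
Let $\Lambda$ be a finite connected $2$--complex with $b_2(\Lambda)\geq2$. There is a Liouville domain $W\simeq\Lambda$, obtained from $C$ by attaching Weinstein handles, with the following properties:
\begin{enumerate}
\item the intersection form of $W$ is negative semidefinite and nonzero, and its radical is generated by a single class $[S]\neq0$;
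\item let $V$ be a $2$--handlebody with $b_2(V)=0$. If there is an orientation--preserving embedding $W_m\to W_n\natural V$ that takes $[S]$ to $\pm[S]$, then $m$ divides $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\Lambda$ is the complex of a presentation $\langle y_1,\dots,y_k\mid r_0,\dots,r_l\rangle$. Since $b_2(\Lambda)>0$, after Nielsen moves on the relators $r_0$ has all exponent sums zero. So for every large $g$ we can write $r_0=\prod_{i=1}^g[u_i,v_i]$ in the free group, allowing trivial factors.

Let $W'\subset Z$ be the union of $C$ and a tubular neighborhood of $S\sm C$. It is homotopy equivalent to $S$. It is obtained from $C$ by attaching $2g$ $1$--handles and then a $0$--framed $2$--handle along a knot $J\# B_g$. Here $J=\partial(I\times e\times x_0)$, and $B_g\subset\#^{2g}S^1\times S^2$ is the attaching circle in the usual handle decomposition of $S\times D^2$. The knot $B_g$ has a Legendrian representative with $tb=2g-1$ \cite{Go98}. Fix a Legendrian representative of $J$, independent of $g$. Then $J\#B_g$ has one with $tb=tb(J)+2g$. We take $g$ so large that this number is positive. After stabilizing the knot, the handles of $W'$ are Weinstein handles.

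Take the boundary sum of $W'$ with a copy of $\natural^kS^1\times B^3$ lying in a small ball of $Z$, and label the new $1$--handles $y_1,\dots,y_k$. Call the result $W''$. Let $p_i,q_i$ be standard generators of $\pi_1(S)$, represented by curves in $(S\sm C)\times S^1\subset\partial W'$. Choose a link in $\partial W''$ whose components represent
\[ p_iu_i^{-1},\quad q_iv_i^{-1}\quad(1\leq i\leq g),\qquad r_1,\dots,r_l, \]
where $r_1,\dots,r_l$ lie in the boundary of the new summand. Let $W$ be obtained by attaching $2$--handles along this link. For any framings we have $W\simeq\Lambda$. Moreover $H_2(W)$ is the orthogonal sum of $\Z[S]$ and a group of rank $b_2(\Lambda)-1\geq 1$ carried by the handles $r_1,\dots,r_l$. If the framings are sufficiently negative, then the handles are Weinstein handles and (1) holds.

The components of the link are nullhomotopic in the exterior of $W''$ in $Z$. Indeed, the $y_j$ are nullhomotopic inside the small ball. The meridian of $S$ bounds a punctured singular fiber. The handles of $S$ lie on regular fibers, where their generators are vanishing cycles. So the link bounds immersed discs in the exterior. Blow up all their intersection points, and then blow up further points on the discs to lower the framings. This shows that, for all sufficiently negative framings, $W$ embeds in a blow--up $Z^*$ of $Z$. We fix such framings.

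It remains to prove (2). Attach $2$--handles to $V$ to obtain a rational homology ball, and let $R$ be its double. Then $W_n\natural V$ embeds in $Z'=Z^*_n\#R$. By Lemma \ref{lem:sw} and (S2), there is a spin$^c$ structure $\s$ on $Z'$ with
\[ c_1(\s)\cdot[S]=2g,\qquad SW(Z',\s)=\pm n. \]
By hypothesis $Z'$ contains a copy of $W_m$, on whose class $[S]$ the class $c_1(\s)$ takes the value $\pm2g$. Undo the surgery in this copy. We obtain a closed manifold $Z''\supset W$ with $Z''_m=Z'$. In $W$ the class $[S]$ is represented by a surface of genus $g$ and square zero, so $SW(Z'',\s)=0$ by (S1). By (S3), $n$ is a multiple of $m$.
\end{proof}

\section{Aspherical closures} \label{sec:closure}

In this section $W$ is any Liouville domain with connected boundary. We embed it in a closed symplectic manifold that is assembled along $\pi_1$--injective hypersurfaces. We need these hypersurfaces to remain injective when $W$ is collapsed to a point.

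A group has \emph{property (FA)} if each of its actions on a tree has a fixed point \cite{Se80}. A countable group with (FA) is finitely generated and has finite abelianization. So a countable locally indicable group contains no nontrivial subgroup with (FA). This applies to free groups, orientable surface groups and their extensions. A manifold, possibly with boundary, is \emph{exhausted by balls} if each compact subset has a neighborhood that is a closed ball.

\begin{definition}
Let $M$ be a compact connected $4$--manifold containing $W$. An \emph{extension} of $M$ is obtained, up to collars, by gluing finitely many compact $4$--manifolds (\emph{blocks}) to $M$ along disjoint compact connected $3$--manifolds (\emph{faces}) in the boundary. We require that:
\begin{enumerate}
\item each block is aspherical, its universal cover is exhausted by balls, and its fundamental group has no nontrivial subgroup with (FA);
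\item each face is a ball or a Haken manifold, and it is $\pi_1$--injective both in its block and in $M/W$.
\end{enumerate}
\end{definition}

By Waldhausen's theorem \cite[Theorem 8.1]{Wa68}, the universal cover of a face is exhausted by balls. If $M'$ is an extension of $M$, then both $M'$ and $M'/W$ are graphs of spaces with injective edge groups. In particular $\pi_1(M)\to\pi_1(M')$ and $\pi_1(M/W)\to\pi_1(M'/W)$ are injective.

\begin{proposition} \label{prop:closure}
$W$ embeds symplectically in a closed symplectic $4$--manifold $X$, with a filtration
\[ W=X^0\subset X^1\subset\dots\subset X^5=X \]
in which each term is an extension of the preceding one.
\end{proposition}

The proof occupies the rest of this section.

\subsection{A chain of multicurves}
By Giroux's theorem \cite{Gi02}, the contact structure on $\partial W$ is supported by an open book $(F,\phi)$ with connected binding and $F\neq D^2$. Our convention is that the mapping torus is $F\times\R/(z,\theta)\sim(\phi(z),\theta+1)$.

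A \emph{net} is a finite system of disjoint properly embedded arcs that cuts $F$ into discs, none of which lies on both sides of the same arc. To obtain a net, take a system of arcs that cuts $F$ into one disc, and double each arc. Any two systems of the latter kind are related by isotopies and arc slides \cite[\S3]{HKM09}. The result of an arc slide can be drawn disjointly from the original system. Two sufficiently close systems are both disjoint from a common parallel copy. Hence there are nets
\[ B_0,\ B_1,\ \dots,\ B_k=\phi(B_0) \]
in which consecutive terms are disjoint. After a small perturbation, the arcs of $B_0,\dots,B_{k-1}$ have pairwise distinct endpoints. The endpoints of $B_k$ are those of $B_0$.

For each arc of $B_0,\dots,B_{k-1}$, attach a narrow band to $F$ at its two endpoints, so as to obtain an oriented surface $F_+$. The cores of the bands close up each $B_i$ to a multicurve $A_i$ in the interior of $F_+$. Here $B_k$ uses the bands of $B_0$. Glue a connected surface $F'$ of genus at least $3$ along all of $\partial F_+$ to obtain a closed surface $\Sigma$, and extend $\phi$ by the identity. Then $A_i\cap A_{i+1}=\emptyset$ and $A_k=\phi(A_0)$.

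\begin{definition}
A multicurve $A\subset\Sigma$ is \emph{admissible} if its components are nonseparating and each piece obtained by cutting $\Sigma$ along $A$ is $\pi_1$--injective in the closed surface $\Sigma/F$.
\end{definition}

Admissibility is preserved by isotopy and by $\phi$.

\begin{lemma} \label{lem:admissible}
Each $A_i$ is admissible.
\end{lemma}

\begin{proof}
A component of $A_i$ is nonseparating, because the cocore of its band closes up in $F'$ to a curve that meets it once.

Cut $F_+$ along $A_i$. The result retracts to a graph with a vertex for each disc of $F\sm B_i$, one edge for each band not used by $A_i$, and two edges for each band used by $A_i$. The surface $F_+/F$ retracts to a rose with one petal for each band, and the graph maps to the rose. Two edges over the same petal are loops at the discs on the two sides of an arc of $B_i$, and these discs are distinct. So the map is locally injective. Hence each component of $F_+\sm A_i$ is $\pi_1$--injective in $F_+/F$.

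The surface $\Sigma/F$ is the union of $F_+/F$ and $F'$ along essential circles. Take an essential loop in $\Sigma\sm A_i$ that meets $\partial F_+$ minimally. If it misses $\partial F_+$, its image is essential by the above. Otherwise it is a union of arcs, none of which is homotopic into $\partial F_+$ within $F'$ or $F_+\sm A_i$. By the injectivity just proved, the images of these arcs in $F'$ and $F_+/F$ have the same property. The normal form theorem for graphs of groups shows that the image of the loop is essential.
\end{proof}

\subsection{The symplectic manifold}
Attach one Weinstein $1$--handle to $W$ for each band of $F_+$, and call the result $X^1$. Its boundary is supported by the open book $(F_+,\phi)$. Let $X^2$ be obtained by attaching $F'\times D^2$ along the binding, with the page framing.

This can be done by first attaching more Weinstein $1$--handles, until the page is $\Sigma$ minus a disc, and then attaching one $2$--handle along the binding. By \cite[Theorem 1.1]{El04}, the symplectic form therefore extends over $X^2$ so as to be positive on the fibers $\Sigma$ of a fibration $\partial X^2\to S^1$. Note that
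\[ X^1/W\simeq F_+/F,\qquad X^2/W\simeq\Sigma/F, \]
and that the inclusion of a fiber in $X^2/W$ is homotopic to the collapsing map.

The holonomy of the characteristic foliation of $\partial X^2$ is an area--preserving map $h\colon\Sigma\to\Sigma$ isotopic to $\phi$. Subdividing an isotopy and using parallel copies as before, we continue our chain to $A_0,\dots,A_d=h(A_0)$ with $d\geq3$. Put $A_{i+d}=h(A_i)$ for all $i\in\Z$. All the $A_i$ are admissible, and consecutive ones are disjoint. We identify
\[ \partial X^2=\Sigma\times\R\,/\,(z,\theta)\sim(h(z),\theta+d), \]
so that the symplectic form restricts to the pull--back of an area form on $\Sigma$.

Extend this flat bundle over the annulus $[0,1]\times\R/d\Z$, whose inner boundary is attached to $X^2$. For $i\in\Z/d$, let $c_i$ be a properly embedded arc in the annulus with both endpoints on the outer boundary. We take it to be a graph over the interval $[i-\frac23,i+\frac23]$. Only consecutive intervals meet, and each endpoint of an interval lies in exactly one other interval.

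Attach an oriented band to the outer boundary at the two endpoints of each $c_i$. Its core closes up $c_i$ to a curve $\beta_i$. Extend the flat bundle over this band so that its holonomy along $\beta_i$ is trivial. The fiberwise area form, plus an area form on the base, is a symplectic form on the bundle, and it glues to the form on $X^2$. The tori
\[ \a\times\beta_i,\qquad \a\ \text{a component of}\ A_i,\quad i\in\Z/d, \]
are Lagrangian. They are pairwise disjoint, because $\beta_i$ meets only $\beta_{i\pm1}$, and $A_i$ misses $A_{i\pm1}$.

Choose a closed $1$--form $\eta_i$ on $\Sigma$ with nonzero period on each component of $A_i$. Choose a closed $1$--form $\zeta_i$ supported in the $i$--th band of the base, with nonzero period on $\beta_i$. The closed form $\sum\eta_i\wedge\zeta_i$ has nonzero integral on each torus. After adding an exact form supported near the tori, it restricts to an area form on each. Add a small multiple of it to the symplectic form. Then the tori become symplectic, the fibers stay symplectic, and nothing changes on $W$.

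Now take the symplectic sum \cite{Go95} with a copy of $T^2\times T^2$ along each torus, using the product framing. This replaces each $\a\times\beta_i\times D^2$ by $\a\times\beta_i\times\Theta$, where $\Theta$ is again a once--punctured torus. Call the resulting symplectic manifold $X^4$. Let $X^3\subset X^4$ be the union of $X^2$ and the part lying over the annulus.

Each component of $\partial X^4$ is a $\Sigma$--bundle over a circle, with symplectic fibers. Since $\Sigma$ has genus at least $3$, its group of area--preserving diffeomorphisms is perfect \cite{KoM05}. So the holonomy is a product of commutators. The component therefore bounds a flat symplectic $\Sigma$--bundle over a surface of positive genus with one boundary circle, as in \cite{El04,KM04}. Gluing in these caps gives the closed symplectic manifold $X=X^5$.

\subsection{The five extensions}
We check that each step is an extension. All blocks except those of Step 4 are bundles of surfaces over surfaces, with no sphere as base or fiber, so they satisfy condition (1). It will also be clear that each face is injective in its block.

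\emph{Steps 1 and 2.} The blocks are the $1$--handles and $F'\times D^2$. The faces are balls and the solid tori $\partial F'\times D^2$. The cores of the latter are the boundary circles of $F_+/F$, which are essential in $F_+/F\simeq X^1/W$.

\emph{Step 3.} Let $D_i$ be the disc between $c_i$ and the outer boundary of the annulus. The sets $\a\times D_i$, for $\a\subset A_i$, are pairwise disjoint. Each has a neighborhood $S^1\times I\times D^2$, with core $\a\times c_i$, which meets the rest of the manifold in a solid torus. The symplectic sum replaces it by $S^1\times I\times\Theta$. Thus $X^3$ is obtained from $X^2$ by attaching blocks $S^1\times I\times\Theta$ along solid tori with cores $\a$. These cores are essential in $\Sigma/F\simeq X^2/W$ by admissibility.

\emph{Step 4.} The block over the $i$--th band is $N\times I$. Here $N$ is the part of $\partial X^3$ over a short interval $\delta$ around an endpoint of $c_i$. It is obtained from $\Sigma\times\delta$ by replacing a neighborhood of each $\a\subset A_i$ by $\a\times\Theta$. Equivalently, it is $\Sigma\times I$ with copies of $S^1\times\Theta$ attached along incompressible annuli. So $N$ is Haken, and a subgroup of $\pi_1(N)$ with (FA) is conjugate into a surface group or into $\pi_1(S^1\times\Theta)$. This gives condition (1).

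\begin{claim}
The face $N$ is $\pi_1$--injective in $X^3/W$.
\end{claim}

Let $M$ be defined like $X^3$, but omitting the sums along $A_i\times c_i$. Let $\Sigma'\subset\partial M$ be the fiber over the end of $\delta$ that lies outside $D_i$. We first show that $\Sigma'$ is injective in $M/W$.

A radial path from this end of $\delta$ to the inner boundary crosses exactly one arc, namely $c_j$ with $j=i+1$ or $j=i-1$. By Step 3, $M/W$ is homotopy equivalent to $\Sigma/F$ with copies of $\a\times\Theta$ attached along the curves $\a$. Consider the subspace
\[ \Sigma/F\ \cup\bigcup_{\a\subset A_j}\a\times\partial\Theta. \]
It is $\pi_1$--injective. Its group is a multiple HNN extension of $\pi_1(\Sigma/F)$, with one stable letter $[\partial\Theta]$ commuting with each $\a\subset A_j$. Pushing $\Sigma'$ along the radial path moves it into this subspace. The resulting map is the collapsing map away from $A_j$, and it wraps an annular neighborhood of each $\a\subset A_j$ once around $\a\times\partial\Theta$.

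Take an essential loop in $\Sigma'$ that meets $A_j$ minimally. If it misses $A_j$, its image is essential by admissibility. Otherwise its image is a word with one stable letter for each crossing. A reduction of this word would come from an arc in the complement of $A_j$ that leaves some $\a$, returns on the same side, and is homotopic into $\a$ in $\Sigma/F$. By admissibility that arc would be homotopic into $\a$ within its piece, contradicting minimality. By Britton's lemma the image is essential. So $\pi_1(\Sigma')\to\pi_1(M/W)$ is injective.

Up to homotopy, the pair $(X^3,N)$ is obtained from $(M,\Sigma')$ by attaching $\a\times\Theta$ to both members along each $\a\subset A_i$. If a group and a subgroup are both amalgamated with the same group along the same subgroup, the smaller amalgam embeds in the larger one, by the normal form theorem. This proves the claim.

\emph{Step 5.} The blocks are the caps, and the faces are the components of $\partial X^4$. Each face fibers over a boundary circle of a surface $\Omega$, which is a disc with $d$ bands. That circle runs along the side of a band, so some fiber is a boundary component of one of the manifolds $N$. This fiber is a retract of $N$, as one sees by collapsing each $\Theta$ to a disc. By the claim, it is injective in $X^3/W$, and hence in $X^4/W$. The fibration extends, up to homotopy, to a map $X^4/W\to\Omega$, and the base circle is essential in $\Omega$. So the whole face is injective in $X^4/W$.

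This completes the proof of Proposition \ref{prop:closure}. \qed

\section{The Diffeomorphism Type of the Closed Manifolds} \label{sec:diffeo}

In this section we prove Theorem \ref{thm:main}. The first two lemmas apply to any closed manifold $X$ with a chain of extensions $W=X^0\subset\dots\subset X^5=X$, where $W$ is an aspherical $2$--handlebody. We write $H=\pi_1(W)$ and $G=\pi_1(X)$. A graph of aspherical spaces with injective edge groups is aspherical. So each $X^j$ is aspherical, and $H$ is a subgroup of $G$.

\begin{lemma} \label{lem:fa}
Suppose that $H$ is nontrivial and has property (FA). Then every subgroup of $G$ isomorphic to $H$ lies in a conjugate of $H$. Moreover, if $H\leq xHx^{-1}$, then $x\in H$.
\end{lemma}

\begin{proof}
Consider the action of $\pi_1(X^j)$ on the Bass--Serre tree of the $j$--th extension. A subgroup isomorphic to $H$ fixes a vertex. It is not conjugate into the group of a block, so it is conjugate into $\pi_1(X^{j-1})$. The first statement follows by descending induction on $j$.

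Edge groups lie in groups of blocks, so $H$ fixes no edge. It therefore fixes exactly one vertex $v$, whose stabilizer is $\pi_1(X^{j-1})$. If $x\in\pi_1(X^j)$ and $H\leq xHx^{-1}$, then $H$ fixes $xv$. Hence $xv=v$ and $x\in\pi_1(X^{j-1})$. Descending induction gives $x\in H$.
\end{proof}

Let $\widehat X$ be the cover of $X$ associated with $H$. The inclusion of $W$ lifts to a homotopy equivalence $W\to\widehat X$.

\begin{lemma} \label{lem:cover}
Every compact subset of $\widehat X$ has a neighborhood, containing $W$, that embeds in $W\natural V$ for some $2$--handlebody $V$ with $b_2(V)=0$. The embedding can be taken to preserve orientation and to induce the identity on $H_2(W)$.
\end{lemma}

\begin{proof}
Call an embedding of $4$--manifolds \emph{neat} if the preimage of the boundary is the boundary. Call a $4$--manifold \emph{small} if each compact subset has an open neighborhood that embeds neatly in a $2$--handlebody with $b_2=0$.

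The universal cover of a block is small. So is the universal cover of $W$. Indeed, a compact subset of it has a neighborhood inside a finite connected union of handles $V$. As there are no $3$--handles, $H_2(V)$ injects into the second homology of the universal cover, which is zero.

Now suppose that a manifold is glued from pieces in the pattern of a tree, along $3$--manifolds that are exhausted by balls. A compact subset $Q$ lies in finitely many pieces, which we may take to form a subtree. In each $3$--manifold joining two of these pieces, choose a ball that is a neighborhood of the intersection with $Q$. In each piece, take a neighborhood of the union of its part of $Q$ and the adjacent balls, and suppose that it embeds neatly in a compact manifold. Gluing these compact manifolds along the images of the balls, we find that a neighborhood of $Q$ embeds neatly in their boundary sum.

The universal cover of $X^j$ is such a tree. Its pieces are universal covers of $X^{j-1}$ and of blocks, and they are glued along universal covers of faces. By induction, the universal cover of each $X^j$ is small.

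The group of a face injects into $\pi_1(X^j/W)$, so its conjugates meet $H$ trivially. Thus $H$ fixes one vertex of the Bass--Serre tree and acts freely on the rest. The cover $\widehat X^j$ associated with $H$ is therefore also such a tree. One piece is $\widehat X^{j-1}$, all other pieces are small, and the gluings are along universal covers of faces. Starting from $\widehat X^0=W$, induction gives the required embedding, in neat form, for each $\widehat X^j$.
\end{proof}

We need a finite aspherical $2$--complex $\Lambda$ with $b_2(\Lambda)\geq2$, whose fundamental group has property (FA) and no nontrivial finite quotient. One is provided by \cite{TW25}:

\begin{theorem} \textbf{\emph{(Titz Mite--Witzel)}} \label{thm:tw}
There is a finite triangle complex $\Lambda$ whose universal cover is a Euclidean building of type $\widetilde C_2$ and thickness $3$, and whose fundamental group has Kazhdan's property (T) and no nontrivial finite quotient. It has one special vertex of each type.
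\end{theorem}

This is the complex denoted $Y_1^2$ in \cite{TW25}. It is aspherical, and property (T) implies property (FA) \cite{Wat82}. The link of a special vertex has $45$ edges, and the link of any other vertex has $9$. So $\Lambda$ has $45$ triangles, $45$ edges and $2+5$ vertices, whence $b_2(\Lambda)\geq\chi(\Lambda)-1=6$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $W\simeq\Lambda$ be given by Proposition \ref{prop:domain}, and let $X\supset W$ be given by Proposition \ref{prop:closure}. The cork $C$ is a symplectic subdomain of $X$. By Lemma \ref{lem:liouville}, each $X_n$ carries a symplectic form $\omega_n$ that agrees with the form of $X$ outside $C$.

There is a homeomorphism $X\to X_n$ that is the identity outside $C$. Since $C$ is contractible, a class in $H^2(X)$ is determined by its restriction to the complement of $C$. So this homeomorphism identifies the symplectic classes and the canonical classes, which proves (1). We use it to identify all the fundamental groups with $G$.

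Each $W_n$ is an aspherical $2$--handlebody, and the chain of extensions from $W$ to $X$ is also one from $W_n$ to $X_n$. So $X_n$ is aspherical, and Lemmas \ref{lem:fa} and \ref{lem:cover} apply to it.

Suppose that a connected finite cover of $X_m$ is diffeomorphic to one of $X_n$. The diffeomorphism induces an isomorphism $\psi\colon G_1\to G_2$ between finite index subgroups of $G$. As $H$ has no nontrivial finite quotient, $G_1$ and $G_2$ contain every conjugate of $H$. By Lemma \ref{lem:fa}, $\psi(H)$ lies in a conjugate $H'$ of $H$, and $\psi^{-1}(H')$ lies in a conjugate $H''$. Then $H\leq H''$, so $H=H''$ by the same lemma, and $\psi(H)=H'$. Hence the diffeomorphism lifts to a diffeomorphism
\[ \Psi\colon\widehat X_m\to\widehat X_n . \]

The map $\Psi$ induces an isomorphism $H_2(W_m)\to H_2(W_n)$. This isomorphism preserves the intersection form or changes its sign, according to the effect of $\Psi$ on orientations. By Proposition \ref{prop:domain}(1), $\Psi$ must preserve orientation, and $\Psi_*[S]=\pm[S]$.

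Choose a compact connected subset of $\widehat X_n$ that contains $W_n\cup\Psi(W_m)$ and is so large that this last equality holds in it. By Lemma \ref{lem:cover} we obtain an orientation--preserving embedding $W_m\to W_n\natural V$, with $b_2(V)=0$, that takes $[S]$ to $\pm[S]$. By Proposition \ref{prop:domain}(2), $m$ divides $n$. The same argument for $\Psi^{-1}$ shows that $n$ divides $m$. As $m,n\geq0$, we conclude that $m=n$.
\end{proof}

\begin{remark}
Theorem \ref{thm:tw} involves a computer calculation, but we need it only for the statement about finite covers. To show that the $X_n$ themselves are pairwise nondiffeomorphic one has $G_1=G_2=G$, and finite quotients of $H$ play no role. For this one can take $\Lambda$ to be the quotient of the building of $SL_3(\Q_p)$ by a torsion--free cocompact lattice of large covolume.
\end{remark}

We return finally to the conjecture of Baldridge and Kirk.

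\begin{proof}[Proof of Corollary \ref{cor:bk}]
Let $G=\pi_1(X_0)$, and let $M$ be any closed oriented $4$--manifold with fundamental group $G$. Then $b_1(M)=b_1(G)$, and $b_2(M)\geq b_2(G)$ by Hopf's theorem. Since $X_n$ is aspherical,
\[ \chi(M)=2-2b_1(M)+b_2(M)\geq 2-2b_1(G)+b_2(G)=\chi(X_n). \]
So every $X_n$ is a minimizer. By Theorem \ref{thm:main}, the $X_n$ are symplectic, have the same intersection form, and are pairwise nondiffeomorphic.
\end{proof}

\end{document}
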